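\documentclass[a4paper,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{punto}[theorem]{}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\e}{\varepsilon}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\SB}{SB}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\CH}{CH}
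\DeclareMathOperator{\UD}{UD}

\begin{document}
\title{Some noncrossed products of prime exponent. Applications.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Brauer group, Crossed products, Amitsur cohomology, Weil restriction, Equivariant Chow groups, Algebras with involution}
\subjclass[2020]{16K20, 16K50, 16S35, 14C15, 12G05}

\begin{abstract}
We prove that, for every prime $p$, there are division algebras of exponent $p$ which are not crossed products. In characteristic different from $p$ they exist in degree $p^3$ if $p$ is odd, and in degree $16$ if $p=2$. In particular, a division algebra with an involution of the first kind need not be a crossed product. The main step is a congruence for the degrees of the closed points on a Weil restriction of a Severi--Brauer variety. As a further consequence we show, in every characteristic, that no constant multiple of the index bounds the least degree of a Galois splitting field of a Brauer class of order $p$.
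\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

We prove that there are noncrossed product division algebras of every prime exponent. More precisely, let $k$ be a field and let $\UD_k(n,e)$ be the generic division algebra of degree $n$ and exponent $e$ over $k$. Suppose that, for some prime $p\neq \operatorname{char}k$,
\begin{equation}\label{condition}
p \text{ is odd and } p^3\mid n,\qquad\text{or}\qquad p=2 \text{ and } 16\mid n.
\end{equation}
Then, whatever the exponent $e$ is, $\UD_k(n,e)$ is not a crossed product, and it does not become one over any finite extension of its centre of degree prime to $p$ (Theorem \ref{main}). Moreover, for any field $k$, any prime $p$ and any positive integer $c$, there is a division algebra $D$ of exponent $p$, with centre containing $k$, such that none of the algebras $D,M_2(D),\dots,M_c(D)$ is a crossed product (Theorem \ref{unbounded}).

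These results concern the comparison of Amitsur cohomology with Galois cohomology. G\'omez-Torrecillas and Mesablishvili \cite{GM} showed that, under a comonadicity hypothesis, the first Amitsur cohomology group describes the relative Picard group even in symmetric monoidal categories. They proposed their exact sequences as a step towards new versions of the seven term sequence of Chase, Harrison and Rosenberg \cite{CHR} (see \cite{AG} for a recent one). In degree two, that sequence is governed by the crossed product construction, and here a basic question has remained open over fields. A Brauer class of index $n$ always comes from an Amitsur $2$-cocycle of a field extension of degree $n$ \cite{Am59}. It comes from a Galois $2$-cocycle of an extension of degree $n$ exactly when its division algebra is a crossed product. Amitsur \cite{Am72} found the first division algebras for which this fails; their exponent equals their degree. Saltman \cite{Sa78} gave examples of exponent $p^3$ and arbitrarily large degree, Rowen \cite{Ro81} gave one of degree $8$ and exponent $4$, and Brussel \cite{Br} constructed examples over $\Q(t)$ and $\Q((t))$. To our knowledge, no example of prime exponent was known, and in particular none with an involution of the first kind. We refer to \cite{ABGV} for a survey of the problem.

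For exponent $p$, condition \eqref{condition} cannot be weakened in our statement. Division algebras of degree $8$ and exponent $2$ are crossed products \cite{Ro78}, and those of degree $p$ or $p^2$ become crossed products over an extension of degree prime to $p$ \cite{Al,RS}.

The proof follows Amitsur's plan \cite{Am72} of finding two algebras that cannot be crossed products for the same group. One of them is his tensor product of symbols, which admits only an elementary abelian group. What has been missing is an algebra of exponent $p$ that does not admit this group. Ours is an inertially split algebra over a field of iterated Laurent series. Such algebras were used for related purposes in \cite{Br,BM}, and the passage from their Galois subfields to the residue algebra is studied in general in \cite{HNW}. This passage reduces the problem to a lower bound for the index of the Weil restriction of a Severi--Brauer variety (see \cite{Kr} for earlier uses of such varieties in questions on splitting fields). As in the computation of torsion indices \cite{To05}, a closed point on a generic twisted flag variety gives a polynomial on a cocharacter lattice. The new ingredient is Theorem \ref{congruence}, a congruence for those polynomials that are invariant under the Galois group. It yields the bound on the index (Theorem \ref{index}). The categorical machinery of \cite{GM} is not needed. The standard facts that we use on torsors, equivariant Chow groups and valuations are stated in the Appendix.

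\section{Preliminaries}

Throughout, $k$ is a field and $p$ is a prime. The characteristic of $k$ is arbitrary unless we say otherwise. General facts on central simple algebras can be found in \cite{Al,Sa99}.

\begin{punto}{\bf Crossed products.}
A central simple $F$-algebra of degree $n$ is a \emph{crossed product} if it contains a Galois field extension of $F$ of degree $n$. Such a subfield splits the algebra, and every splitting field of degree $n$ embeds in it. So, for a division algebra $D$ of degree $n$, the algebra $M_s(D)$ is a crossed product if and only if $D$ has a Galois splitting field of degree $sn$. The \emph{exponent} of an algebra is the order of its class in $\Br(F)$.
\end{punto}

\begin{punto}\label{generic}{\bf Generic torsors and generic algebras.}
Let $\G$ be a smooth affine algebraic group over $k$. There are a linear representation $V$ of $\G$ and a nonempty invariant open subset $U\subseteq V$ which is a $\G$-torsor over a variety $U/\G$ (see \cite{To99}). The generic fibre of $U\to U/\G$ is called a \emph{generic $\G$-torsor}.

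Let $e$ be a divisor of $n$ with the same prime factors as $n$. For a field $F\supseteq k$, the image of $H^1(F,\GL_n/\mu_e)\to H^1(F,\PGL_n)$ consists of the algebras of degree $n$ and exponent dividing $e$ (see \cite{BM}). We write $\UD_k(n,e)$ for the algebra attached to a generic $\GL_n/\mu_e$-torsor. It is a division algebra of degree $n$ and exponent $e$. The choice of $V$ and $U$ will not matter.
\end{punto}

\begin{punto}{\bf Indices and Weil restrictions.}
The \emph{index} $\ind X$ of a variety $X$ over $F$ is the greatest common divisor of the degrees of its closed points. It divides $[E:F]$ whenever $E/F$ is finite and $X(E)\neq\emptyset$. For a finite separable extension $L/F$ and a central simple $L$-algebra $Q$, we denote by $\SB(Q)$ the Severi--Brauer variety of $Q$ and by $R_{L/F}\SB(Q)$ its Weil restriction. The $E$-points of the latter are the $(E\otimes_FL)$-points of $\SB(Q)$.
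\end{punto}

\begin{punto}\label{notation}{\bf Notation.}
We let $\Gamma$ be an elementary abelian $p$-group of rank $m$, written additively, and put
\[
N=p^m,\qquad d=(p-1)N,\qquad \Omega=\Gamma\times\Z/p,\qquad
m_p=\begin{cases}2&\text{if $p$ is odd,}\\ 3&\text{if $p=2$.}\end{cases}
\]
The group $\Gamma$ acts freely on $\Omega$ by translation of the first coordinate.

Let $\zeta$ be a primitive complex $p$-th root of unity, $\pi=\zeta-1$ and $\OO=\Z_{(p)}[\zeta]$. Then $\OO$ is a discrete valuation ring with uniformizer $\pi$ and residue field $\FF_p$, and $p\OO=\pi^{p-1}\OO$. This ring is unrelated to $k$.
\end{punto}

\section{Invariant forms associated to an elementary abelian group}\label{forms}

Let $M$ be the lattice of linear forms $\sum_{\omega\in\Omega}n_\omega x_\omega$ with $n_\omega\in\Z$ and $\sum n_\omega\equiv0 \pmod p$. The subring $R$ of $\Z[x_\omega:\omega\in\Omega]$ generated by $M$ is the symmetric algebra of $M$. We regard its elements as functions on $\Q(\zeta)^\Omega$, where $\Gamma$ acts by $(gy)(\gamma,l)=y(\gamma+g,l)$.

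To a map $\e:\Gamma\to\langle\zeta\rangle$ we attach the vector $y_\e\in\Q(\zeta)^\Omega$ given by
\[
y_\e(\gamma,l)=\e(\gamma)\,\zeta^l/\pi .
\]
All its coordinates lie in $1/\pi+\OO$, and $p/\pi\in\OO$. Hence every form in $M$, and so every element of $R$, takes a value in $\OO$ at $y_\e$.

In this section we fix a $\Gamma$-invariant element $f\in R$ that is homogeneous of degree $d$. We study the sum
\begin{equation}\label{Sigma}
\Sigma(f)=\sum_{\e:\Gamma\to\langle\zeta\rangle}\Phi(\e),\qquad\text{where}\qquad \Phi(\e)=f(y_\e)\prod_{\gamma\in\Gamma}\e(\gamma).
\end{equation}

\subsection{Expansion along characters}
Let $H\subseteq\Gamma$ be a subgroup of rank $h\geq2$, and choose a complement $C$ of $H$ in $\Gamma$. Let $\chi_1,\dots,\chi_h$ be a basis of the group of characters $\Gamma\to\langle\zeta\rangle$ that are trivial on $C$. Let $\eta:\Gamma\to\langle\zeta\rangle$ be a map which is constant on the cosets of $H$.

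Put $\II=\{0,\dots,p-1\}^h$. For $t,I\in\II$ we write $\chi^t=\prod_i\chi_i^{t_i}$, $|I|=\sum_iI_i$ and $\binom tI=\prod_i\binom{t_i}{I_i}$, and we define vectors $z_t$ and $b_I$ by
\[
z_t=y_{\chi^t\eta},\qquad b_I(\gamma,l)=y_\eta(\gamma,l)\prod_{i=1}^h(\chi_i(\gamma)-1)^{I_i}.
\]
By the binomial theorem, $z_t=\sum_I\binom tI b_I$, and each $b_I$ is a $\Z$-linear combination of the $z_t$. Taking indeterminates $u_I$, we may therefore write
\begin{equation}\label{expansion}
f\Big(\sum_{I\in\II}u_Ib_I\Big)=\sum_s c_s\,u^s,\qquad c_s\in\OO,
\end{equation}
where $s=(s_I)_{I\in\II}$ runs over the families of nonnegative integers with sum $d$, and $u^s=\prod_Iu_I^{s_I}$. When $I$ is the $i$-th unit vector, we write $b_{(i)}$, $u_{(i)}$, $s_{(i)}$ for $b_I$, $u_I$, $s_I$.

\begin{lemma}\label{higher}
The coefficient $c_s$ is divisible by $\pi^{\ell(s)}$, where $\ell(s)=\sum_{I\neq0}s_I(|I|-1)$.
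\end{lemma}
\begin{proof}
Every form in $M$ takes a value in $\OO$ at $b_0=y_\eta$. For $I\neq0$ it takes a value in $\pi^{|I|-1}\OO$ at $b_I$, because all the coordinates of $b_I$ lie in this ideal. Since $f$ is a sum of products of forms in $M$, the result follows.
\end{proof}

The next lemma builds on the familiar fact that, on a free permutation module, an orbit sum of monomials of low degree vanishes modulo $p$ at the fixed vectors (cf. \cite{EK}).

\begin{lemma}\label{orbit}
Suppose that $s_{(i)}>0$, and let $q$ be the largest power of $p$ dividing $s_{(i)}$.
\begin{itemize}
\item[(i)] If $pq\leq|H|$, then $c_s$ is divisible by $|H|/pq$.
\item[(ii)] If $pq=|H|$ and $p$ is odd, then $c_s$ is divisible by $\pi$.
\end{itemize}
\end{lemma}
\begin{proof}
Take indeterminates $v_t$, $t\in\II$, and expand
\[
f\Big(y+\sum_tv_tz_t\Big)=\sum_r f_r(y)\,v^r .
\]
The forms in $M$ have integer coefficients and take values in $\OO$ at the $z_t$. So each $f_r$ is a homogeneous polynomial with coefficients in $\OO$. For $g\in H$ we have $gz_t=\chi^t(g)z_t$. The invariance of $f$ then gives
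\begin{equation}\label{semi}
f_r(gy)=\theta_r(g)f_r(y)\quad\text{for all } g\in H,\qquad\text{where }\ \theta_r=\prod_t(\chi^t)^{-r_t}.
\end{equation}

Put $b=b_{(i)}$, let $w$ be another indeterminate, and consider the coefficient of $w^qu^s/u_{(i)}^q$ in $f(wb+\sum_Iu_Ib_I)$. By \eqref{expansion}, it equals $\binom{s_{(i)}}{q}c_s$. On the other hand, $\sum_Iu_Ib_I=\sum_tv_t(u)z_t$ for some linear forms $v_t(u)$ with integer coefficients. So the same coefficient is a $\Z$-linear combination of the values $f_r(b)$ with $\deg f_r=q$. As $\binom{s_{(i)}}{q}$ is prime to $p$, it is enough to prove both assertions with $c_s$ replaced by such a value $f_r(b)$.

(i) The vector $b$ lies in $\OO^\Omega$ and is fixed by the subgroup $H_i=H\cap\ker\chi_i$, which has index $p$ in $H$. If $\theta_r$ is not trivial on $H_i$, then $f_r(b)=0$ by \eqref{semi}. Otherwise, $f_r$ is an $\OO$-linear combination of $H_i$-orbit sums of monomials of degree $q$. Since $H_i$ permutes the variables freely, the order of the stabilizer of such a monomial divides $q$. Hence the length of its orbit is a multiple of $|H_i|/q=|H|/pq$. All the monomials of one orbit take the same value at $b$, and this value is in $\OO$. This proves (i).

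(ii) We work modulo $\pi$. By \eqref{semi}, the reduction of $f_r$ is $H$-invariant, so it is a linear combination of $H$-orbit sums of monomials of degree $q=|H_i|$. If a monomial is not fixed by $H_i$, its $H$-orbit is a union of $H_i$-orbits of length divisible by $p$, and the orbit sum vanishes at $b$. A monomial of degree $q$ which is fixed by $H_i$ is the product of the variables indexed by a single $H_i$-orbit in $\Omega$. Write $\chi_i(\gamma)=\zeta^{a(\gamma)}$ with $a:\Gamma\to\FF_p$. Then $b(\gamma,l)\equiv a(\gamma)\pmod\pi$, and $a(H)=\FF_p$. So the $H$-orbit sum of this monomial takes at $b$ the value
\[
\sum_{c\in\FF_p}c^q=\sum_{c\in\FF_p}c ,
\]
which is zero because $p$ is odd.
\end{proof}

We now sum over the characters, as in the proof of the Chevalley--Warning theorem. Put
\[
\sigma(H,\eta)=\sum_{t\in\II}f(y_{\chi^t\eta}).
\]

\begin{proposition}\label{charsum}\leavevmode
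\begin{itemize}
\item[(i)] If $m\geq m_p$, then $\sigma(\Gamma,1)\in\pi\OO$.
\item[(ii)] If $j\geq2$, $m\geq p^{2j}$ and $[\Gamma:H]\leq p^{j-2}$, then $\sigma(H,\eta)\in p^j\OO$ for every $\eta$.
\end{itemize}
\end{proposition}
\begin{proof}
Substituting $u_I=\binom tI$ in \eqref{expansion} and summing over $t$, we get
\begin{equation}\label{factor}
\sigma(H,\eta)=\sum_sc_s\prod_{i=1}^h\kappa_i(s),\qquad\text{where}\qquad \kappa_i(s)=\sum_{a=0}^{p-1}\prod_{I\in\II}\binom{a}{I_i}^{s_I}
\end{equation}
and $0^0=1$. Say that $i$ \emph{occurs} in $s$ if there is an $I$ with $s_I>0$ and $I_i>0$. If $i$ does not occur in $s$, then $\kappa_i(s)=p$.

(i) Here $H=\Gamma$ and $h=m$. Suppose that the term of \eqref{factor} indexed by $s$ is not divisible by $\pi$. By Lemma \ref{higher}, $s_I=0$ whenever $|I|\geq2$. Thus $\kappa_i(s)=\sum_aa^{s_{(i)}}$. This is prime to $p$ only if $s_{(i)}$ is a positive multiple of $p-1$. By Lemma \ref{orbit}, $s_{(i)}$ is also a multiple of $N$ if $p$ is odd, and of $N/2$ if $p=2$. Hence, for every $i$, we have $s_{(i)}\geq d$ if $p$ is odd and $s_{(i)}\geq d/2$ if $p=2$. Since $\sum_is_{(i)}\leq d$, this contradicts $m\geq m_p$.

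(ii) Consider an $s$ with $c_s\notin p^j\OO$. By Lemma \ref{higher}, $\ell(s)<j(p-1)$. As $|I|\leq2(|I|-1)$ for $|I|\geq2$, at most $2j(p-1)$ indices $i$ occur in $s$ through some $I$ with $|I|\geq2$. Any other index $i$ occurring in $s$ has $s_{(i)}>0$, and then $s_{(i)}\geq|H|/p^j$ by Lemma \ref{orbit}(i). The number of these is at most $p^jd/|H|\leq(p-1)p^{2j-2}$. Since $h\geq p^{2j}-(j-2)$, the number of indices that do not occur in $s$ is at least
\[
p^{2j}-(j-2)-2j(p-1)-(p-1)p^{2j-2}\ \geq\ j+p\,(p^{2j-2}-2j)\ \geq\ j.
\]
So every term of \eqref{factor} is divisible by $p^j$.
\end{proof}

\subsection{The congruence}

\begin{theorem}\label{congruence}
Let $f\in R$ be $\Gamma$-invariant and homogeneous of degree $d$.
\begin{itemize}
\item[(i)] If $m\geq m_p$, then $\Sigma(f)\in p\pi\OO$.
\item[(ii)] If $j\geq2$ and $m\geq p^{2j}$, then $\Sigma(f)\in p^j\OO$.
\end{itemize}
\end{theorem}
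\begin{proof}
The group $\Gamma\times\langle\zeta\rangle$ acts on the maps $\e$, the first factor by translation and the second by multiplication. The function $\Phi$ of \eqref{Sigma} has values in $\OO$. It is constant on orbits, because $f$ is $\Gamma$-invariant and $p$ divides both $d$ and $N$. Let $H_\e$ be the subgroup of those $g\in\Gamma$ for which $\e(\gamma+g)/\e(\gamma)$ does not depend on $\gamma$. The orbit of $\e$ has $p\,[\Gamma:H_\e]$ elements. For a subgroup $H\subseteq\Gamma$, put
\[
\Sigma_{=H}=\sum_{H_\e=H}\Phi(\e),\qquad \Sigma_{\supseteq H}=\sum_{H_\e\supseteq H}\Phi(\e).
\]
Then
\begin{equation}\label{strata}
\Sigma(f)=\sum_H\Sigma_{=H},\qquad \Sigma_{=H}\in p\,[\Gamma:H]\,\OO .
\end{equation}

Suppose that $H$ has rank at least $2$. We have $H_\e\supseteq H$ if and only if $H$ acts on $\e$ through a character. This means that $\e=\chi^t\eta$ for a unique $t\in\II$ and a unique $\eta$ constant on the cosets of $H$. The elements of $H$ add up to zero, so the product of the values of such an $\e$ on any coset of $H$ is $1$. Therefore
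\begin{equation}\label{closed}
\Sigma_{\supseteq H}=\sum_\eta\sigma(H,\eta).
\end{equation}

For $H=\Gamma$ the maps $\eta$ are the $p$ constants, and $\Sigma_{=\Gamma}=p\,\sigma(\Gamma,1)$. By \eqref{strata}, $\Sigma(f)\equiv\Sigma_{=\Gamma}\pmod{p^2}$. So (i) follows from Proposition \ref{charsum}(i).

To prove (ii) it suffices, by \eqref{strata}, to show that $\Sigma_{=H}\in p^j\OO$ when $[\Gamma:H]\leq p^{j-2}$. By M\"obius inversion, $\Sigma_{=H}$ is a $\Z$-linear combination of the sums $\Sigma_{\supseteq H'}$ with $H'\supseteq H$. These lie in $p^j\OO$ by \eqref{closed} and Proposition \ref{charsum}(ii).
\end{proof}

\section{Division algebras related to generic Weil restrictions}\label{weil}

Let $\GL_p^\Gamma\rtimes\Gamma\subseteq\GL(k^\Omega)=\GL_{pN}$ be the group generated by the block diagonal matrices, with one block of size $p$ for each element of $\Gamma$, and by the permutations of the blocks given by translation. It contains the group scheme $\mu_p$ of scalar matrices, and we put
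\[
\G_\Gamma=(\GL_p^\Gamma/\mu_p)\rtimes\Gamma,\qquad Y_\Gamma=(\PP^{p-1})^\Gamma .
\]
The group $\G_\Gamma$ is smooth, with identity component $\G_\Gamma^\circ=\GL_p^\Gamma/\mu_p$. It acts in the evident way on the variety $Y_\Gamma$, whose dimension is $d$.

\subsection{Invariant cycles}

\begin{proposition}\label{cycles}
Let $V$ be a linear representation of $\G_\Gamma$, and let $W\subseteq Y_\Gamma\times V$ be an invariant closed subscheme of pure codimension $d$. Write the direct image of $[W]$ on $V$ as $\delta[V]$, with $\delta\in\Z$.
\begin{itemize}
\item[(i)] If $m\geq m_p$, then $p^2$ divides $\delta$.
\item[(ii)] If $j\geq2$ and $m\geq p^{2j}$, then $p^j$ divides $\delta$.
\end{itemize}
\end{proposition}
\begin{proof}
We may assume that $k$ is algebraically closed. Let $T=\mathbb G_m^\Omega/\mu_p$ be the diagonal torus of $\G_\Gamma$. Its character lattice is $M$, so the $T$-equivariant Chow ring of a point is the ring $R$ of Section \ref{forms}. By \ref{localization}, $W$ defines a class
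\[
\xi\in\CH^d_T(Y_\Gamma\times V)=\CH^d_T(Y_\Gamma)
\]
whose direct image in $R$ is $\delta$. If $n\in\G_\Gamma(k)$ normalizes $T$, then the invariance of $W$ gives
\begin{equation}\label{normalizer}
\xi|_{nP}=n\cdot(\xi|_P)\qquad\text{for every $T$-fixed point $P\in Y_\Gamma$}.
\end{equation}

Let $P_0\in Y_\Gamma$ be the point all of whose components are the coordinate point with index $0\in\Z/p$. Put $f=\xi|_{P_0}$, a homogeneous element of $R$ of degree $d$. The group $\Gamma$ normalizes $T$ and fixes $P_0$, so $f$ is $\Gamma$-invariant by \eqref{normalizer}. Up to sign, the product of the weights of the tangent space at $P_0$ is
\[
\Delta=\prod_{\gamma\in\Gamma}\ \prod_{l\neq0}\,(x_{\gamma,l}-x_{\gamma,0}).
\]

The cyclic permutation matrices in the blocks form a group $(\Z/p)^\Gamma$. It normalizes $T$ and permutes the $T$-fixed points of $Y_\Gamma$ simply transitively. By \eqref{normalizer} and the localization formula \eqref{Bott},
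\[
\pm\delta=\sum_{w\in(\Z/p)^\Gamma}w\cdot\frac f\Delta .
\]
This is an identity of rational functions of the $x_\omega$, and we evaluate it at the vector $y_1$ attached to the constant map $1$. The translates of $y_1$ under $(\Z/p)^\Gamma$ are the vectors $y_\e$, each obtained once. Moreover,
\[
\Delta(y_\e)=\nu^N\prod_{\gamma}\e(\gamma)^{p-1}=\nu^N\prod_\gamma\e(\gamma)^{-1},\qquad\text{where}\quad\nu=\prod_{l=1}^{p-1}\frac{\zeta^l-1}{\pi}\in\OO^\times .
\]
Thus $\pm\nu^N\delta=\Sigma(f)$. Since $\Z\cap p\pi\OO=p^2\Z$ and $\Z\cap p^j\OO=p^j\Z$, Theorem \ref{congruence} completes the proof.
\end{proof}

\subsection{The index of the Weil restriction}\label{setup}
From now on we assume that $m\geq m_p$. Choose $U\subseteq V$ for the group $\G_\Gamma$ as in \ref{generic}, and put
\[
K=k(U/\G_\Gamma),\qquad L=k(U/\G_\Gamma^\circ).
\]
Then $L/K$ is a Galois field extension with group $\Gamma$. The generic torsor and the homomorphism $\G_\Gamma\to\GL_{pN}/\mu_p$ give a central simple $K$-algebra $B$ of degree $pN$ and exponent dividing $p$. Over $L$, the generic torsor is induced from a $\G_\Gamma^\circ$-torsor. Hence the projection $\G_\Gamma^\circ\to\GL_p/\mu_p$ on the block with index $0$ gives a central simple $L$-algebra $Q$ of degree $p$. The inclusion $\GL_p^\Gamma\to\GL_{pN}$ and the projection $\GL_p^\Gamma\to\GL_p$ both restrict to the identity on $\mu_p$. So $B\otimes_KL$ and $Q$ come from the same element of the flat cohomology group $H^2(L,\mu_p)$, and
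\begin{equation}\label{BQ}
[B\otimes_KL]=[Q]\quad\text{in }\Br(L).
\end{equation}

For a subgroup $\Gamma'\subseteq\Gamma$ with fixed field $K'$, consider the $K'$-variety
\[
X_{\Gamma'}=R_{L/K'}\SB(Q).
\]

\begin{theorem}\label{index}
Let $m'$ be the rank of $\Gamma'$.
\begin{itemize}
\item[(i)] If $m'\geq m_p$, then $p^2$ divides $\ind X_{\Gamma'}$.
\item[(ii)] If $j\geq2$ and $m'\geq p^{2j}$, then $p^j$ divides $\ind X_{\Gamma'}$.
\end{itemize}
\end{theorem}
\begin{proof}
Put $\G'=\G_\Gamma^\circ\rtimes\Gamma'$, so that $K'=k(U/\G')$. Let $\tau$ be the generic fibre of $U\to U/\G'$. The group $\G'$ acts on $Y_{\Gamma'}$, its identity component acting through the blocks indexed by $\Gamma'$. Since $\Gamma'$ permutes the factors of $Y_{\Gamma'}$ simply transitively, the twisted form $(Y_{\Gamma'}\times\tau)/\G'$ is the Weil restriction from $L$ to $K'$ of the twisted form of the factor with index $0$. That is, it is $X_{\Gamma'}$.

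Take a closed point of $X_{\Gamma'}$ of degree $\delta$. Its inverse image in $Y_{\Gamma'}\times\tau$ is finite and flat of degree $\delta$ over $\tau$. The closure $W$ of this inverse image in $Y_{\Gamma'}\times V$ is $\G'$-invariant and of pure dimension $\dim V$, and the direct image of $[W]$ on $V$ is $\delta[V]$.

Choose a group homomorphism $\rho:\Gamma\to\Gamma'$ that is the identity on $\Gamma'$. The map
\[
\GL_p^{\Gamma'}\to\GL_p^\Gamma,\qquad(g_{\gamma'})_{\gamma'\in\Gamma'}\longmapsto(g_{\rho(\gamma)})_{\gamma\in\Gamma},
\]
is $\Gamma'$-equivariant and preserves the scalars. So it induces a homomorphism $\G_{\Gamma'}\to\G'$, which is compatible with the two actions on $Y_{\Gamma'}$. Thus $V$ is a representation of $\G_{\Gamma'}$, and $W$ is $\G_{\Gamma'}$-invariant. Now apply Proposition \ref{cycles} with $\Gamma'$ in place of $\Gamma$.
\end{proof}

We shall use the theorem through the following observation.

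\begin{lemma}\label{point}
Let $\wt E$ be a finite field extension of $L$ that splits $B$. Let $S$ be a subgroup of $\Aut(\wt E/K)$ which restriction to $L$ maps isomorphically onto a subgroup $\Gamma'$ of $\Gamma$. Then $\ind X_{\Gamma'}$ divides $[\wt E:L]$.
\end{lemma}
\begin{proof}
The fixed field $\wt E^S$ contains $K'=L^{\Gamma'}$. Since $S$ acts faithfully on $L$, we have $\wt E^SL=\wt E$. Also $[\wt E:\wt E^S]=|S|=[L:K']$. Hence $\wt E^S\otimes_{K'}L\simeq\wt E$, and $[\wt E^S:K']=[\wt E:L]$. By \eqref{BQ}, $\wt E$ splits $Q$, so $X_{\Gamma'}$ has a point over $\wt E^S$.
\end{proof}

In particular, $L$ does not split $B$: otherwise we could take $\wt E=L$ and $S=\Gamma$, against Theorem \ref{index}(i). So $Q$ is a division algebra.

\subsection{A division algebra of exponent $p$}
Let $\psi_1,\dots,\psi_m$ be a basis of $\Hom(\Gamma,\Q/\Z)$. Over the field $F=K((t_1))\cdots((t_m))$, consider the class
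\begin{equation}\label{alpha}
\alpha=[B\otimes_KF]+\sum_{i=1}^m(\psi_i,t_i)\in\Br(F),
\end{equation}
where $(\psi_i,t_i)$ is the class of the cyclic algebra defined by $\psi_i$ and $t_i$. Clearly $p\alpha=0$. We write $D_m$ for the division algebra in the class $\alpha$.

The standard valuation $v$ of $F$ is Henselian. It is trivial on $K$, its residue field is $K$, and its value group $vF$ is free on $v(t_1),\dots,v(t_m)$. For a finite extension $E$ of $F$ we denote by $\ol E$ the residue field of $E$, viewed in an algebraic closure of $K$, and we put $\wt E=\ol EL$.

\begin{proposition}\label{residue}
Let $F_1/F$ be a finite extension of degree prime to $p$, with residue field $K_1$. Let $E/F_1$ be a finite extension that splits $\alpha$. Then $[K_1:K]$ is prime to $p$, and:
\begin{itemize}
\item[(i)] $\wt E$ splits $B$;
\item[(ii)] $[\wt E:K_1L]\leq[E:F_1]/N$;
\item[(iii)] if $E/F_1$ is Galois, then $\wt E/K_1$ is normal and $\Aut(\wt E/K_1)\to\Gamma$ is surjective; if moreover $\Gal(E/F_1)$ is an elementary abelian $p$-group, then so is $\Aut(\wt E/K_1)$.
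\end{itemize}
\end{proposition}
\begin{proof}
By \ref{henselian}, both $[K_1:K]$ and $[vF_1:vF]$ are prime to $p$. In particular, $\Gal(K_1L/K_1)=\Gamma$.

(i) The field $EL$ splits $\alpha$ and all the classes $(\psi_i,t_i)$, so it splits $B$. Its residue field is $\wt E$. As $\SB(B)$ is projective over $K$, a point of this variety over $EL$ specializes to a point over $\wt E$.

(ii) Let $\Gamma_0=\Gal(\wt E/\ol E)\subseteq\Gamma$. Consider the injective homomorphism
\[
\Gamma\to(vF\otimes\Q)/vF,\qquad \gamma\longmapsto\sum_i\psi_i(\gamma)\,v(t_i).
\]
Since $E$ splits $\alpha$, the ramification map \eqref{ramification} of $E$ vanishes on $\alpha$. This says that the above homomorphism carries $\Gamma_0$ into $vE/vF$. So $|\Gamma_0|$ divides $[vE:vF]$ and, being a power of $p$, it divides $[vE:vF_1]$. Therefore
\[
N\,[\wt E:K_1L]=[\wt E:K_1]=|\Gamma_0|\,[\ol E:K_1]\leq[vE:vF_1]\,[\ol E:K_1]\leq[E:F_1].
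\]

(iii) By \ref{henselian}, $\ol E/K_1$ is normal and $\Aut(\ol E/K_1)$ is a quotient of $\Gal(E/F_1)$. Hence $\wt E/K_1$ is normal, and its automorphism group maps onto $\Gal(K_1L/K_1)=\Gamma$. This automorphism group embeds in $\Aut(\ol E/K_1)\times\Gamma$, which gives the last assertion.
\end{proof}

\begin{theorem}\label{example}
Let $m\geq m_p$. The division algebra $D_m$ has degree $p^{m+1}$ and exponent $p$. If $F_1/F$ is a finite extension of degree prime to $p$, then $D_m$ is not split by any Galois extension of $F_1$ with group $(\Z/p)^{m+1}$.
\end{theorem}
\begin{proof}
A maximal subfield of $Q$ has degree $pN$ over $K$, and its compositum with $F$ splits $\alpha$. Conversely, let $E/F$ be a finite extension that splits $\alpha$. By Proposition \ref{residue}, $\wt E$ splits the division algebra $Q$, and $p\leq[\wt E:L]\leq[E:F]/N$. So $D_m$ has degree $pN=p^{m+1}$. In particular $\alpha\neq0$, and the exponent is $p$.

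Suppose that $E/F_1$ is Galois with group $(\Z/p)^{m+1}$ and splits $D_m$. By Proposition \ref{residue}, $[\wt E:K_1L]\leq p$, and $[K_1L:L]=[K_1:K]$ is prime to $p$. Thus $p^2$ does not divide $[\wt E:L]$. By the same proposition, $\wt E$ splits $B$, and $\Aut(\wt E/K_1)\to\Gamma$ is a surjection of elementary abelian $p$-groups. This surjection has a section, so Lemma \ref{point} shows that $\ind X_\Gamma$ divides $[\wt E:L]$. This contradicts Theorem \ref{index}(i).
\end{proof}

\section{Applications}

We now apply the results of Section \ref{weil}, first to generic algebras and then to Galois splitting fields of degree larger than the index.

\subsection{Generic division algebras}

\begin{theorem}\label{main}
Let $p\neq\operatorname{char}k$. Suppose that $p^3\mid n$ if $p$ is odd, and that $16\mid n$ if $p=2$. Let $e$ be any divisor of $n$ with the same prime factors as $n$. Then $\UD_k(n,e)$ is not a crossed product, and it does not become one over any finite extension of its centre of degree prime to $p$.
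\end{theorem}
\begin{proof}
Write $n=p^{m+1}n'$ with $n'$ prime to $p$. Then $m\geq m_p$. Suppose that $\UD_k(n,e)$ becomes a crossed product with group $G$ over an extension of degree prime to $p$. Let $P$ be a Sylow $p$-subgroup of $G$, so that $|P|=p^{m+1}$. The fixed field of $P$ still has degree prime to $p$ over the centre of $\UD_k(n,e)$, and it has a Galois extension with group $P$ that splits the algebra.

Let $D$ be any division algebra of degree $p^{m+1}$ and exponent $p$ whose centre $F_D$ contains $k$. The field $F_D$ is infinite, and $M_{n'}(D)$ has degree $n$ and exponent dividing $e$. By Proposition \ref{specialization}, there are a finite extension $F_1/F_D$ of degree prime to $p$ and a Galois extension $E/F_1$ that splits $D$ and whose group is isomorphic to a subgroup of $P$. Since $D\otimes F_1$ is a division algebra, $p^{m+1}$ divides $[E:F_1]$. Hence $\Gal(E/F_1)\simeq P$.

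Taking for $D$ the algebra of Proposition \ref{symbols}, we see that $P\simeq(\Z/p)^{m+1}$. Taking $D=D_m$, we then contradict Theorem \ref{example}.
\end{proof}

A central simple algebra has an involution of the first kind if and only if its exponent divides $2$ \cite{Al}. Division algebras of degree $2$ or $4$ are crossed products \cite{Al}. Together with the results of \cite{Ro78} and \cite{Al,RS} recalled in the Introduction, Theorem \ref{main} therefore gives:

\begin{corollary}
Let $\operatorname{char}k\neq2$. Then $\UD_k(2^r,2)$ is a crossed product if and only if $r\leq3$. Thus $16$ is the least degree of a noncrossed product division algebra with an involution of the first kind over a field containing $k$.
\end{corollary}

\begin{corollary}
Let $p\neq\operatorname{char}k$ be an odd prime. Then $\UD_k(p^r,p)$ becomes a crossed product over some finite extension of degree prime to $p$ if and only if $r\leq2$.
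\end{corollary}

\subsection{Galois splitting fields}
For somewhat larger $m$ there is no need to compare two algebras, and the restriction on the characteristic disappears.

\begin{theorem}\label{direct}
Let $k$ be any field. Suppose that $m\geq4$ if $p$ is odd, and that $m\geq7$ if $p=2$. Then $D_m$ is not a crossed product.
\end{theorem}
\begin{proof}
Suppose that $E/F$ is Galois of degree $pN$ and splits $D_m$. By Proposition \ref{residue}, $\wt E$ splits $Q$ and $[\wt E:L]\leq p$, so $[\wt E:L]=p$. Moreover, $G=\Aut(\wt E/K)$ maps onto $\Gamma$. The kernel $G_0$ has order $1$ or $p$, and so it is central in the $p$-group $G$.

If $p$ is odd, the $p$-th power map of $G$ induces a linear map $\Gamma\to G_0$, whose kernel has rank at least $3$. The commutator induces an alternating form on this kernel, and we let $\Gamma'$ be a totally isotropic plane for it. If $p=2$, squaring induces a quadratic form $\Gamma\to G_0$ in at least $7$ variables over $\FF_2$. Such a form vanishes on a subspace $\Gamma'$ of dimension $3$.

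In both cases $\Gamma'$ has rank $m_p$, and its inverse image in $G$ is elementary abelian. So some subgroup $S\subseteq G$ maps isomorphically onto $\Gamma'$. By Lemma \ref{point}, $\ind X_{\Gamma'}$ divides $p$. This contradicts Theorem \ref{index}(i).
\end{proof}

Lower bounds for the degrees of Galois splitting fields were obtained by Tignol and Amitsur \cite{TA} for generic algebras whose exponent equals their degree. In prime exponent we have:

\begin{theorem}\label{unbounded}
Let $k$ be any field and $c$ a positive integer. Choose $j$ with $p^j>pc$, and let $m\geq(p^{2j}+2j)^2$. Then every finite Galois extension of $F$ that splits $D_m$ has degree greater than $c\cdot\deg D_m$. In particular, $M_s(D_m)$ is not a crossed product for $1\leq s\leq c$.
\end{theorem}
\begin{proof}
Note that $j\geq2$. Suppose that $E/F$ is Galois of degree at most $cpN$ and splits $D_m$. By Proposition \ref{residue}, $\wt E$ splits $B$, we have $[\wt E:L]\leq pc<p^j$, and $\Aut(\wt E/K)$ maps onto $\Gamma$. A Sylow $p$-subgroup $P$ of $\Aut(\wt E/K)$ also maps onto $\Gamma$, with a kernel $P_0$ of order less than $p^j$.

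Since $|P|\geq p^m$, a maximal abelian normal subgroup $A$ of $P$ has order $p^a$ with $a(a+1)/2\geq m$ (see \cite[III.7.3]{Hu}). Hence $a\geq p^{2j}+2j$. The image of $A$ in $\Gamma$ has rank at least $a-j$, so the subgroup $A[p]$ of the elements of order dividing $p$ has rank at least $a-j$ too. Let $S$ be a complement of $A[p]\cap P_0$ in $A[p]$. Then $S$ maps isomorphically onto a subgroup $\Gamma'\subseteq\Gamma$ of rank at least $a-2j\geq p^{2j}$. By Theorem \ref{index}(ii) and Lemma \ref{point}, $p^j$ divides $[\wt E:L]$, a contradiction.
\end{proof}

For a finite separable field extension $E/F$, the second Amitsur cohomology group $\mathcal H^2(E/F,\mathbb G_m)$ is isomorphic to the relative Brauer group $\Br(E/F)$ \cite{Am59}. Taking for $E$ a separable maximal subfield of $D_m$, we can restate Theorem \ref{unbounded} as follows.

\begin{corollary}
For every field $k$, prime $p$ and positive integer $c$, there are a field $F\supseteq k$, a finite separable extension $E/F$ and an element of order $p$ in $\mathcal H^2(E/F,\mathbb G_m)$ whose Brauer class does not come from $H^2(\Gal(E'/F),E'^\times)$ for any Galois extension $E'/F$ with $[E':F]\leq c\,[E:F]$.
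\end{corollary}

\begin{remark}
Formula \eqref{alpha} also defines a Brauer class over $K(t_1,\dots,t_m)$. This class is killed by $p$, is split by an extension of degree $p^{m+1}$, and restricts to $\alpha$. So its division algebra has degree $p^{m+1}$ and exponent $p$, and Theorems \ref{direct} and \ref{unbounded} hold for it as well. Its centre is finitely generated over $k$.
\end{remark}

\begin{remark}
Our obstruction survives extensions of degree prime to $p$. It therefore says nothing about algebras of odd exponent $p$ and degree $p$ or $p^2$. We do not know whether Theorem \ref{main} holds when $p=\operatorname{char}k$. In that case, Theorem \ref{direct} gives examples of degree $p^5$ for odd $p$, and of degree $2^8$ for $p=2$.
\end{remark}

\appendix

\section{Some standard facts on torsors, cycles and valuations}

\begin{punto}{\bf Specialization.}
We need the following form of the specialization argument of \cite{Am72,Sa78,RS}.
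\end{punto}

\begin{proposition}\label{specialization}
Suppose that some finite extension of the centre of $\UD_k(n,e)$, of degree prime to $p$, has a finite Galois extension with group $P$ that splits $\UD_k(n,e)$. Let $A$ be a central simple algebra of degree $n$ and exponent dividing $e$ over an infinite field $F\supseteq k$. Then some finite extension $F_1/F$ of degree prime to $p$ has a Galois extension that splits $A$ and whose group is isomorphic to a subgroup of $P$.
\end{proposition}
\begin{proof}
Let $\G=\GL_n/\mu_e$, let $U\subseteq V$ be as in \ref{generic}, and let $\mathcal A$ be the Azumaya algebra on $U/\G$ defined by the torsor $U$. By spreading out, we find a nonempty open subset $Z\subseteq U/\G$, a finite locally free morphism $Z_1\to Z$ of rank prime to $p$, and a $P$-torsor $Z_2\to Z_1$, such that $\mathcal A$ becomes a matrix algebra over $Z_2$.

The algebra $A$ comes from a $\G$-torsor $\tau$ over $F$. By Hilbert's theorem 90, the twist of $V$ by $\tau$ is an $F$-vector space. The twist of the inverse image of $Z$ in $U$ is a nonempty open subset of this space, so it has an $F$-point. The image $z\in Z(F)$ of that point satisfies $\mathcal A_z\simeq A$. The fibre of $Z_1$ over $z$ has degree prime to $p$. Hence one of its points has a residue field $F_1$ of degree prime to $p$ over $F$. The fibre of $Z_2$ over this point is a $P$-torsor over $F_1$, and any of its connected components gives the required extension.
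\end{proof}

\begin{punto}\label{localization}{\bf Equivariant Chow groups.}
Let a split torus $T$ act on a smooth projective variety $Y$. The equivariant Chow ring of a point is the symmetric algebra over $\Z$ of the character lattice of $T$. If $V$ is a representation of $T$, then pull-back gives an isomorphism $\CH_T^*(Y)\simeq\CH_T^*(Y\times V)$, which is compatible with the direct images along $Y\to\operatorname{Spec}k$ and $Y\times V\to V$. An invariant closed subscheme of pure codimension $d$ has a class in $\CH^d_T$. For all this, see \cite{EG1}.

Suppose that the fixed points of $T$ on $Y$ are finitely many and rational. For a fixed point $P$, let $\Delta_P$ be the product of the weights of $T$ on the tangent space at $P$. The localization formula of \cite{EG2} says that the direct image of $\xi\in\CH^*_T(Y)$ in the equivariant Chow ring of a point equals
\begin{equation}\label{Bott}
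\sum_{P\in Y^T}\frac{\xi|_P}{\Delta_P},
\end{equation}
the sum being computed in the field of fractions of that ring.
\end{punto}

\begin{punto}\label{henselian}{\bf Henselian fields.}
Our reference is \cite{TW}. Let $E/F$ be a finite extension of Henselian valued fields. By Ostrowski's theorem, $[vE:vF]\,[\ol E:\ol F]$ divides $[E:F]$. If $E/F$ is Galois, then $\ol E/\ol F$ is normal and $\Gal(E/F)\to\Aut(\ol E/\ol F)$ is surjective.

Let $E_{nr}$ be the maximal unramified extension of $E$. Its Galois group $\mathcal G$ is the absolute Galois group of $\ol E$. The valuation $E_{nr}^\times\to vE$ induces the \emph{ramification map}
\begin{equation}\label{ramification}
\Br(E_{nr}/E)=H^2(\mathcal G,E_{nr}^\times)\longrightarrow H^2(\mathcal G,vE)=\Hom\big(\mathcal G,(vE\otimes\Q)/vE\big).
\end{equation}
It vanishes on the classes that come from a subfield on which $v$ is trivial. For a character $\psi$ of $\mathcal G$ and $t\in E^\times$, it sends the class $(\psi,t)$ to the homomorphism $g\mapsto\psi(g)v(t)$.
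\end{punto}

The last result is due to Amitsur \cite{Am72}; see \cite{RS} for extensions of degree prime to $p$.

\begin{proposition}\label{symbols}
Let $p\neq\operatorname{char}k$, let $\ol k$ be an algebraic closure of $k$, and put $F_0=\ol k((a_1))((b_1))\cdots((a_r))((b_r))$. The tensor product $D$ of the symbol algebras $(a_i,b_i)_p$, $1\leq i\leq r$, is a division algebra over $F_0$ of degree $p^r$ and exponent $p$. If $F_1/F_0$ is finite of degree prime to $p$, then every extension of $F_1$ of degree $p^r$ that splits $D$ is Galois with group $(\Z/p)^r$.
\end{proposition}
\begin{proof}
The algebra $D$ is a totally ramified division algebra with value group $\frac1pvF_0$ (see \cite{TW}). As $[vF_1:vF_0]$ is prime to $p$, the division algebra $D\otimes F_1$ is totally ramified with value group $\frac1pvF_1$. A splitting field $E$ of degree $p^r$ over $F_1$ embeds in it. So $E/F_1$ is totally and tamely ramified, and $vE/vF_1$ has exponent $p$. Since $F_1$ is Henselian and contains a primitive $p$-th root of unity, $E/F_1$ is a Kummer extension of exponent $p$.
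\end{proof}

\begin{thebibliography}{99}

\bibitem{Al} A. A. Albert, \emph{Structure of algebras}, Amer. Math. Soc. Colloq. Publ. 24, 1939.

\bibitem{Am59} S. A. Amitsur, \emph{Simple algebras and cohomology groups of arbitrary fields}, Trans. Amer. Math. Soc. \textbf{90} (1959), 73--112.

\bibitem{Am72} S. A. Amitsur, \emph{On central division algebras}, Israel J. Math. \textbf{12} (1972), 408--420.

\bibitem{AG} A. E. Antony and Y. Ginosar, \emph{Actions of central Morita monoidal groupoids, and seven term exact sequences of all types}, arXiv:2610.18101.

\bibitem{ABGV} A. Auel, E. Brussel, S. Garibaldi and U. Vishne, \emph{Open problems on central simple algebras}, Transform. Groups \textbf{16} (2011), 219--264.

\bibitem{BM} S. Baek and A. Merkurjev, \emph{Essential dimension of central simple algebras}, Acta Math. \textbf{209} (2012), 1--27.

\bibitem{Br} E. Brussel, \emph{Noncrossed products and nonabelian crossed products over $\Q(t)$ and $\Q((t))$}, Amer. J. Math. \textbf{117} (1995), 377--393.

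\bibitem{CHR} S. U. Chase, D. K. Harrison and A. Rosenberg, \emph{Galois theory and Galois cohomology of commutative rings}, Mem. Amer. Math. Soc. \textbf{52} (1965).

\bibitem{EG1} D. Edidin and W. Graham, \emph{Equivariant intersection theory}, Invent. Math. \textbf{131} (1998), 595--634.

\bibitem{EG2} D. Edidin and W. Graham, \emph{Localization in equivariant intersection theory and the Bott residue formula}, Amer. J. Math. \textbf{120} (1998), 619--636.

\bibitem{EK} J. Elmer and M. Kohls, \emph{Zero-separating invariants for finite groups}, J. Algebra \textbf{411} (2014), 92--113.

\bibitem{GM} J. G\'omez-Torrecillas and B. Mesablishvili, \emph{Some exact sequences associated with adjunctions in bicategories. Applications}, arXiv:1610.00905.

\bibitem{HNW} T. Hanke, D. Neftin and A. Wadsworth, \emph{Galois subfields of tame division algebras}, Israel J. Math. \textbf{211} (2016), 367--389.

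\bibitem{Hu} B. Huppert, \emph{Endliche Gruppen I}, Springer, 1967.

\bibitem{Kr} D. Krashen, \emph{Corestrictions of algebras and splitting fields}, Trans. Amer. Math. Soc. \textbf{362} (2010), 4781--4792.

\bibitem{Ro78} L. H. Rowen, \emph{Central simple algebras}, Israel J. Math. \textbf{29} (1978), 285--301.

\bibitem{Ro81} L. H. Rowen, \emph{Division algebra counterexamples of degree $8$}, Israel J. Math. \textbf{38} (1981), 51--57.

\bibitem{RS} L. H. Rowen and D. J. Saltman, \emph{Prime to $p$ extensions of division algebras}, Israel J. Math. \textbf{78} (1992), 197--207.

\bibitem{Sa78} D. J. Saltman, \emph{Noncrossed products of small exponent}, Proc. Amer. Math. Soc. \textbf{68} (1978), 165--168.

\bibitem{Sa99} D. J. Saltman, \emph{Lectures on division algebras}, CBMS Regional Conference Series in Mathematics 94, Amer. Math. Soc., 1999.

\bibitem{TA} J.-P. Tignol and S. A. Amitsur, \emph{Kummer subfields of Malcev--Neumann division algebras}, Israel J. Math. \textbf{50} (1985), 114--144.

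\bibitem{TW} J.-P. Tignol and A. R. Wadsworth, \emph{Value functions on simple algebras, and associated graded rings}, Springer, 2015.

\bibitem{To99} B. Totaro, \emph{The Chow ring of a classifying space}, Proc. Sympos. Pure Math. 67, Amer. Math. Soc., 1999, 249--281.

\bibitem{To05} B. Totaro, \emph{The torsion index of the spin groups}, Duke Math. J. \textbf{129} (2005), 249--290.

\end{thebibliography}

\end{document}
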